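# Exact Asymptotics of Least Median of Squares and Maximum Score Estimators in Growing Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Least median of squares and maximum score are the classical examples of cube root estimation. With a fixed number $p$ of covariates, their limit laws are non-normal and have no closed form. When $p$ grows with the sample size $n$, only error bounds have been available, and only for maximum score. We determine the first-order behavior of both estimators whenever $p\to\infty$ and $p/n\to0$, for covariates with independent components and bounded fourth moments, and under general heteroscedasticity. The norm of the error, divided by $(p/n)^{1/3}$, concentrates at an explicit constant. The coordinates of the error have a normal empirical distribution on the scale $n^{-1/3}p^{-1/6}$, which leads to Wald intervals with a tuning-free variance estimator. We also find the exact overfitting bias of the optimal value, and show that the least median of squares scale estimator keeps its usual normal limit if and only if $p=o(n^{1/4})$. The proof writes the quantile criterion as a level crossing and reduces the resulting problem to the ground state of a spherical spin glass.

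## 1 Introduction

Many robust procedures optimize a count or a quantile of the data. The least median of squares (LMS) estimator of Rousseeuw (1984) minimizes the median absolute residual. The maximum score estimator of Manski (1975) maximizes the number of correctly predicted binary responses, and is thus empirical risk minimization for linear classifiers. Kim and Pollard (1990) proved that, for fixed $p$, both converge at rate $n^{-1/3}$ to the maximizer of a Gaussian process with quadratic drift.

Inference in fixed dimension is difficult, and the ordinary bootstrap fails (Abrevaya and Huang, 2005). Remedies include subsampling (Delgado et al., 2001), a modified bootstrap (Cattaneo et al., 2020), and changing the criterion (Horowitz, 1992; N. Liu et al., 2026). Chiang and Rafi (2026) treat dependent data.

Much less is known when $p$ grows. The closest work is Mukherjee et al. (2021), who bound the error of maximum score by $(p/n)^{1/3}$ up to a logarithmic factor, under design conditions more general than ours. Learning curves of noisy perceptrons have been computed by the non-rigorous replica method (Seung et al., 1992; Uezu and Kabashima, 1996). Exact asymptotics are well developed for convex losses (El Karoui et al., 2013; Donoho and Montanari, 2016; Sur and Candès, 2019), and have been studied for nonconvex ones (S. X. Liu et al., 2026). To our knowledge, the exact error and the limit distribution of a cube root estimator in growing dimension have remained open. For LMS we know of no rate.

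We solve this problem in the whole range $p\to\infty$, $p/n\to0$. Our starting point is an idea of Zhou et al. (2022), who study quantile-optimal treatment rules in fixed dimension. They express the optimal quantile as the level at which a maximized probability crosses a threshold. This gives a rate for the level before anything is known about the maximizer, and the level then enters as a nuisance parameter. Related reductions appear in Kim and Pollard (1990) and Wang et al. (2018). In growing dimension the argument controls the level to order $(p/n)^{1/2}$, which is negligible on the scale $(p/n)^{1/3}$ for every $p=o(n)$.

The remaining problem cannot be treated by weak convergence, because its index set grows. We compare it with Lévy's Brownian motion on $\mathbb R^p$, whose maximum we evaluate by the Parisi formula for spherical spin glasses. The answer is simpler than in fixed dimension: the error behaves like an isotropic normal vector, whose variance depends on the model through two scalars.

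Section 2 describes the estimators. Section 3 gives their asymptotic distribution, the behavior of the optimal value, and confidence intervals. Section 4 treats maximum score, and Section 5 evaluates the constants in examples. Conditions are collected in the Appendix and proofs in the supplement.

## 2 Estimation with a quantile criterion

### 2.1 Preliminaries

For each $n$ we observe independent copies $Z_1,\dots,Z_n$ of a variable $Z$ that includes a covariate vector $X\in\mathbb R^p$. Its law $P$ may depend on $n$, and $\mathbb P_n$ is the empirical measure. Throughout,
$$
p\to\infty,\qquad \rho:=(p/n)^{1/3}\to0 .
$$

Consider first the linear model $Y=X^T\beta_0+\varepsilon$, where $\varepsilon$ has a symmetric unimodal density $f(\cdot\mid x)$ given $X=x$. Fix $\tau\in(0,1)$ and integers $k$ with $k/n=\tau+O(p/n)$. The least quantile of squares (LQS) estimator $\hat\beta$ is any minimizer of the $k$th smallest of the numbers $|Y_i-X_i^T\beta|$. We denote the minimum value by $\hat v$, and the $\tau$th quantile of $|\varepsilon|$ by $v_0$. LMS corresponds to $\tau=1/2$, and the usual choice $k=\lfloor n/2\rfloor+\lfloor(p+1)/2\rfloor$ is allowed.

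### 2.2 The optimal value as a level crossing

Put $\theta=\beta-\beta_0$, $\hat\theta=\hat\beta-\beta_0$ and $m_{\theta,v}(Z)=I(|\varepsilon-X^T\theta|\le v)$. Then
$$
v_0=\inf\Big\{v:\sup_\theta Pm_{\theta,v}\ge\tau\Big\},\qquad 
\hat v=\inf\Big\{v:\sup_\theta \mathbb P_nm_{\theta,v}\ge k/n\Big\}. \tag{1}
$$
This is the regression analogue of the representation in Section 3.2 of Zhou et al. (2022).

**Lemma 1.** *Under (C1) and (C5), $\hat v-v_0=O_p\{(p/n)^{1/2}\}$, and almost surely*
$$
k/n\le \mathbb P_nm_{\hat\theta,\hat v}\le\sup_\theta\mathbb P_nm_{\theta,\hat v}\le (k+p)/n .
$$

### 2.3 A general class of estimators

We now let $m_{\theta,v}(Z)=\psi(Z,X^T\theta,v)$ for a general bounded function $\psi$. We study any pair $(\hat\theta,\hat v)$ such that
$$
\hat v-v_0=o_p(\rho),\qquad \mathbb P_nm_{\hat\theta,\hat v}\ge\sup_{\theta\in\mathbb R^p}\mathbb P_nm_{\theta,\hat v}-o_p(\rho^2). \tag{2}
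$$
By Lemma 1, LQS satisfies (2). Conditions (C3) and (C4) say that, for small $s$ and $t$,
$$
\begin{aligned}
E\big[\{\psi(Z,s,v_0)-\psi(Z,t,v_0)\}^2\mid X\big]&\approx w(X)|s-t|,\\
E\big[\psi(Z,s,v_0)-\psi(Z,0,v_0)\mid X\big]&\approx-\tfrac12h(X)s^2 .
\end{aligned}
$$
For LQS, $w(x)=2f(v_0\mid x)$ and $h(x)=-2f'(v_0\mid x)$. Write $\bar w=Ew(X)$ and $\bar h=Eh(X)$, and define
$$
r_n=\left(\frac{3\sqrt3}{4\sqrt\pi}\,\frac{\bar w}{\bar h^2}\,\frac pn\right)^{1/3}. \tag{3}
$$

*Remark 1.* Condition (C1) asks for independent standardized covariates and allows an intercept. Our estimators are equivariant under invertible linear maps. If the covariate vector is $AX$, with $X$ satisfying (C1), the results therefore apply to $A^T(\hat\beta-\beta_0)$. Other dependence structures, and the regime in which $p/n$ stays away from zero, are not covered.

## 3 Asymptotic theory

We establish two kinds of results.

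- The error $\hat\theta$ behaves like a $N(0,r_n^2I_p/p)$ vector.
- The empirical criterion overshoots by three times the amount that is lost in the population criterion.

### 3.1 Asymptotic distribution of the estimated parameter

**Theorem 1.** *Assume (C1)–(C4) and (2), and let $g\sim N(0,I_p)$. For every deterministic sequence of $1$-Lipschitz functions $\varphi_n:\mathbb R^p\to\mathbb R$,*
$$
\varphi_n(\hat\theta/r_n)-E\varphi_n(g/\sqrt p)\to0\quad\text{in probability.}
$$
*In particular $\|\hat\theta\|/r_n\to1$ in probability. These conclusions hold for LQS under (C1) and (C5).*

*Remark 2.* The constant arises as follows. Let $B$ be Lévy's Brownian motion on $\mathbb R^p$, that is, the centered Gaussian field with $B(0)=0$ and $E\{B(s)-B(t)\}^2=\|s-t\|$. Lemma 4 shows that its maximum over the unit sphere is asymptotic to $\Gamma\sqrt p$, where
$$
\Gamma=(27/2)^{1/4}.
$$
Put $\sigma^2=\bar w\sqrt{2/\pi}$. At distance $r$ from the truth, the criterion gains $\Gamma\sigma\sqrt{pr/n}$ from the noise and loses $\bar hr^2/2$ from the drift. The difference is largest at $r=r_n$.

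### 3.2 Estimating the optimal value

Let $M(\theta)=P(m_{\theta,v_0}-m_{0,v_0})$.

**Theorem 2.** *Assume (C1)–(C4) and (2). Then, in probability,*
$$
\frac{-M(\hat\theta)}{\bar hr_n^2}\to\frac12,\qquad 
\frac{\sup_\theta\mathbb P_n(m_{\theta,\hat v}-m_{0,\hat v})}{\bar hr_n^2}\to\frac32 .
$$
*For LQS, under (C1) and (C5),*
$$
\bar w(\hat v-v_0)=\frac1n\sum_{i=1}^n\{\tau-I(|\varepsilon_i|\le v_0)\}-\frac32\bar hr_n^2+o_p(n^{-1/2}+\rho^2). \tag{4}
$$
*Hence $\sqrt n\,\bar w(\hat v-v_0)\to N\{0,\tau(1-\tau)\}$ in distribution if and only if $p=o(n^{1/4})$.*

*Remark 3.* The value $\hat v$ is the basis of the robust scale estimate used to flag outliers. By (4), its downward bias has order $(p/n)^{2/3}$. A degrees-of-freedom correction of order $p/n$ cannot remove it.

### 3.3 Inference without resampling

Let $\hat\theta^{(1)}$ and $\hat\theta^{(2)}$ be the estimators computed from the two halves of the sample, each satisfying (2) for its own half. Define the observable quantity
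$$
\hat r_n=2^{-5/6}\|\hat\theta^{(1)}-\hat\theta^{(2)}\|=2^{-5/6}\|\hat\beta^{(1)}-\hat\beta^{(2)}\| .
$$

**Corollary 1.** *Under the assumptions of Theorem 1, the following hold.*

*(a) $\hat r_n/r_n\to1$ in probability.*

*(b) The empirical distribution of $\sqrt p\,\hat\theta_j/\hat r_n$, $1\le j\le p$, converges weakly in probability to $N(0,1)$.*

*(c) Suppose that the law of $\hat\theta$ is invariant under permutations of the coordinates in a set $J_n$, with $\liminf|J_n|/p>0$. Then $\sqrt p\,\hat\theta_j/\hat r_n\to N(0,1)$ in distribution for $j\in J_n$.*

By (b), the fraction of coefficients covered by the intervals $\hat\beta_j\pm z\,\hat r_n/\sqrt p$, with $z$ a normal quantile, tends to the nominal level. By (c), each interval with $j\in J_n$ has the nominal asymptotic coverage.

*Remark 4.* Part (c) applies to the slopes of LQS when the non-constant covariates are identically distributed, $\varepsilon$ is independent of $X$, and ties are broken symmetrically. If $X\sim N(0,I_p)$ and tie-breaking is rotation invariant, it extends to every unit contrast. We make no claim about an individual exceptional coordinate, such as the intercept.

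## 4 The maximum score estimator

Let $Y=\operatorname{sign}(X_0+X^T\beta_0+\varepsilon)$, where $\varepsilon$ has conditional median zero given $(X_0,X)$. The coefficient of the scalar covariate $X_0$ is normalized to one. The maximum score estimator $\hat\beta$ is any maximizer over $\mathbb R^p$ of $\mathbb P_n\{Y\,I(X_0+X^T\beta>0)\}$.

Write $U=X_0+X^T\beta_0$. In this section $f(u\mid x)$ is the conditional density of $U$ given $X=x$, and
$$
a(u,x)=f(u\mid x)\,E(Y\mid U=u,X=x).
$$

**Theorem 3.** *Assume (C1) and (C6). Then Theorem 1 and Corollary 1 hold for $\hat\theta=\hat\beta-\beta_0$, with $w(x)=f(0\mid x)$ and $h(x)=\partial_ua(0,x)$. The misclassification probability of the fitted rule exceeds the Bayes risk by $\{1/2+o_p(1)\}\bar hr_n^2$. Its training error is smaller than that of the Bayes rule by $\{3/2+o_p(1)\}\bar hr_n^2$.*

No parametric form is imposed on the heteroscedasticity, which may involve all the covariates.

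## 5 Numerical values of the constants

The entries below are evaluations of (3) and Theorems 2 and 3; no simulations were run. The errors are independent of the covariates, and $X$ is any design satisfying (C1). In the last row, $X_0\sim N(0,1)$ is independent of $X$, and $\beta_0=0$.

| Estimator | Error law | $\Vert\hat\beta-\beta_0\Vert$ | Second quantity |
|---|---|---|---|
| LMS | standard normal | $1.36\,\rho$ | relative bias term in $\hat v$: $-2.79\,\rho^2$ |
| LMS | standard Cauchy | $1.32\,\rho$ | relative bias term in $\hat v$: $-2.62\,\rho^2$ |
| Maximum score | standard normal | $1.42\,\rho$ | excess risk: $0.323\,\rho^2$ |

## Appendix: Regularity Conditions

The constant $K$ does not depend on $n$, and $\mathcal I=[v_0-1/K,\,v_0+1/K]$.

**(C1)** The coordinates of $X$ are independent, with $EX_j^2=1$ and $EX_j^4\le K$ for all $j$, and $EX_j=0$ for $j\ge2$.

**(C2)** $|\psi|\le K$. The class $\{m_{\theta,v}:\theta\in\mathbb R^p,v\in\mathcal I\}$ is suitably measurable. For every probability measure $\nu$ and every $\epsilon\in(0,1]$, it can be covered by $(K/\epsilon)^{Kp}$ balls of radius $\epsilon$ in $L_2(\nu)$.

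**(C3)** There is a function $w$, with $0\le w\le K$ and $\bar w\ge1/K$, such that for all real $s,t$ and all $v,v'\in\mathcal I$,
$$
E\big[\{\psi(Z,s,v)-\psi(Z,t,v')\}^2\mid X\big]\le K(|s-t|+|v-v'|),
$$
$$
\Big|E\big[\{\psi(Z,s,v_0)-\psi(Z,t,v_0)\}^2\mid X\big]-w(X)|s-t|\Big|\le K(s^2+t^2).
$$

**(C4)** Let $\mu(X,s,v)=E\{\psi(Z,s,v)-\psi(Z,0,v)\mid X\}$. The map $s\mapsto\mu(X,s,v_0)$ is nondecreasing for $s\le0$ and nonincreasing for $s\ge0$. There is a function $h$, with $|h|\le K$, such that for all real $s$ and all $v\in\mathcal I$,
$$
|\mu(X,s,v_0)+h(X)s^2/2|\le K|s|^3,\qquad |\mu(X,s,v)-\mu(X,s,v_0)|\le K\min(|s|,1)|v-v_0| .
$$
The eigenvalues of $Q=E\{h(X)XX^T\}$ are at least $1/K$.

**(C5)** (LQS.) For every $x$, the density $f(\cdot\mid x)$ is symmetric and nonincreasing on $[0,\infty)$. It and its first two derivatives are bounded by $K$. Moreover $f(v_0\mid x)\ge1/K$ and $-f'(v_0\mid x)\ge1/K$.

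**(C6)** (Maximum score.) The functions $f$, $\partial_uf$, $\partial_ua$ and $\partial_u^2a$ are bounded by $K$, and $u\,a(u,x)\ge0$. Moreover $Ef(0\mid X)\ge1/K$, and the eigenvalues of $E\{\partial_ua(0,X)XX^T\}$ are at least $1/K$.

*Remark.* Condition (C1) implies $EXX^T=I_p$ and $E(X^Tu)^4\le C\|u\|^4$. Conditions (C2)–(C4) are dimension-uniform versions of the usual cube root assumptions. The sign condition in (C6) expresses the conditional median restriction.

## Supplementary material: Proof of theory

Constants $c,C>0$ depend only on $K$, $\tau$ and, once it has been fixed, the radius $R$. We write $\mathbb D=\mathbb P_n-P$ and $\mathbb B_R=\{t\in\mathbb R^p:\|t\|\le R\}$. We use Dudley's entropy bound, Sudakov's minoration and concentration on the sphere (see Vershynin, 2018), together with the following four results.

**(T1)** Let $\mathcal F$ be a class bounded by $C$, with uniform covering numbers at most $(C/\epsilon)^{Cp}$, and with $Pf^2\le s^2$ for $f\in\mathcal F$. With $\Lambda=p\log(2+1/s)$,
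$$
E\sup_{f\in\mathcal F}|\mathbb Df|\le C\big(s\sqrt{\Lambda/n}+\Lambda/n\big)
$$
(Chernozhukov et al., 2014, Corollary 5.1). For a class of $N$ functions, Bernstein's inequality gives the same bound with $\Lambda=\log(2N)$.

**(T2)** Consider two Gaussian vectors in $\mathbb R^N$ with equal means. If the variances of corresponding increments differ by at most $\gamma$, their expected maxima differ by at most $\sqrt{\gamma\log N}$. If these variances are ordered, so are the expected maxima (Chatterjee, 2005).

**(T3)** If a Gaussian field has variances at most $C/p$, its supremum is sub-Gaussian about its mean with variance parameter $C/p$. Hence the expected supremum over a union of $N$ sets exceeds the largest of the $N$ expected suprema by at most $C\sqrt{(\log N)/p}$.

**(T4)** Let $\zeta(q)=\sum_{j\ge1}c_jq^j$ have nonnegative coefficients and radius of convergence greater than one. Let $H$ be the centered Gaussian field on the unit sphere of $\mathbb R^p$ with covariance $\zeta(s^Tt)$. Then
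$$
\lim_{p\to\infty}\frac{E\sup H}{\sqrt p}=\frac12\inf_\phi\Big\{\zeta'(0)\phi(0)+\int_0^1\Big(\zeta''\phi+\frac1\phi\Big)\Big\},
$$
where $\phi$ ranges over the positive, nonincreasing, concave functions on $[0,1]$. This zero-temperature Parisi formula is due to Jagannath and Tobasco (2017) and Chen and Sen (2017), and rests on Talagrand (2006) and Chen (2013). There the linear term is a deterministic external field. That is equivalent to the form above, by rotation invariance and $\|g\|/\sqrt p\to1$.

### S.1 The level and the rate of convergence

We begin with the level, which can be controlled without locating $\hat\theta$.

**Proof of Lemma 1.** The first two inequalities are immediate. By the definition of $\hat v$, for any $\theta$ at most $k-1$ absolute residuals are smaller than $\hat v$.

Almost surely, for every $(\theta,v)$, at most $p+1$ absolute residuals equal $v$. Otherwise, for some choice of $p+2$ indices and signs, the corresponding errors would lie in a subspace of dimension at most $p+1$ determined by the covariates. This has conditional probability zero. The last inequality follows.

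Let $F_0(v)=P(|\varepsilon|\le v)$. Symmetry and unimodality give $\sup_\theta Pm_{\theta,v}=F_0(v)$. Intersections of two halfspaces in $\mathbb R^{p+1}$ form a class of VC dimension $O(p)$, so (T1) gives
$$
\sup_{\theta,v}|\mathbb Dm_{\theta,v}|=O_p\{(p/n)^{1/2}\}.
$$
Therefore $F_0(\hat v)-\tau=O_p\{(p/n)^{1/2}\}$. By (C5), $F_0'\ge c$ on a neighborhood of $v_0$ of fixed size. ∎

From now until Section S.4 we assume (C1)–(C4) and (2).

Let $D=Q-\bar hI_p$. The products $X_iX_j$, $i<j$, are orthonormal, so $\operatorname{var}(X^TAX)\le C\|A\|_{HS}^2$ for symmetric $A$, where $\|\cdot\|_{HS}$ is the Hilbert–Schmidt norm. Since $\|D\|_{HS}^2=\operatorname{cov}\{h(X),X^TDX\}$, we obtain
$$
\|D\|_{HS}\le C. \tag{5}
$$
Thus $\bar h=\operatorname{tr}(Q)/p+o(1)$ is bounded away from zero, and $r_n\asymp\rho$.

By (C4), $M(\theta)=-\theta^TQ\theta/2+O(\|\theta\|^3)$, and $M$ is nonincreasing along rays from the origin. Consequently
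$$
M(\theta)\le-c\min(\|\theta\|,1)^2 . \tag{6}
$$

**Lemma 2.** *Give pairs $z=(\theta,v)$ the norm $|z|=\max(\|\theta\|,|v|)$. Let $\Theta_b$ be the set of $z\in\mathbb R^p\times\mathcal I$ within distance $b$ of $(0,v_0)$. For $\rho^2\le\eta\le b\le1$,*
$$
E\sup_{z,z'\in\Theta_b,\ |z-z'|\le\eta}|\mathbb D(m_z-m_{z'})|\le C\rho^{3/2}\sqrt{\eta\log(3b/\eta)}+C\rho^{7/3}.
$$

**Proof.** By (C3), $P(m_z-m_{z'})^2\le C|z-z'|$. Put $\eta_j=2^{-j}\eta$, and stop at the first $j$ with $\eta_j\le\rho^2$. Chain $z$ and $z'$ through $\eta_j$-nets of $\Theta_b$, which can be taken of cardinality at most $(3b/\eta_j)^{p+1}$.

By the finite version of (T1), the links at step $j$ contribute at most
$$
C\rho^{3/2}\sqrt{\eta_j\log(3b/\eta_j)}+C\rho^3\log(1/\rho).
$$
There are $O\{\log(1/\rho)\}$ steps, and the first terms sum to a constant multiple of their value at $j=0$.

The remaining links, from the finest net to arbitrary points, have second moments at most $C\rho^2$. By (C2) and (T1) they contribute at most $C\rho^{5/2}\log(1/\rho)$. ∎

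Define the local process
$$
L_n(t)=(\bar hr_n^2)^{-1}\,\mathbb P_n(m_{r_nt,v_0}-m_{0,v_0}).
$$

**Lemma 3.** *We have $\|\hat\theta\|=O_p(\rho)$. For each fixed $R$,*
$$
\sup_{t\in\mathbb B_R}\big|(\bar hr_n^2)^{-1}\mathbb P_n(m_{r_nt,\hat v}-m_{0,\hat v})-L_n(t)\big|=o_p(1).
$$

**Proof.** By (2), there is a sequence $\lambda_n\to0$ in $[\rho,1]$ such that, with probability tending to one,
$$
|\hat v-v_0|\le\lambda_n\rho,\qquad \mathbb P_n(m_{\hat\theta,\hat v}-m_{0,\hat v})\ge-\rho^2 .
$$
Write $b(\theta)=\min(\|\theta\|,1)$. For $|v-v_0|\le\rho$, (6) and (C4) give
$$
P(m_{\theta,v}-m_{0,v})\le-c\,b(\theta)^2+K\rho\,b(\theta).
$$
If $\|\hat\theta\|\ge R_0\rho$ with $R_0$ large, it follows that $\mathbb D(m_{\hat\theta,\hat v}-m_{0,\hat v})\ge c\,b(\hat\theta)^2/2$.

By (T1), this excludes $\|\hat\theta\|>1/2$ with probability tending to one. On a shell $2^{j-1}\rho<\|\theta\|\le2^j\rho\le1$, Lemma 2 and Markov's inequality bound its probability by $C2^{-3j/2}$. Summing over $2^j\ge R_0$ proves the first claim.

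For the second claim, replace $\hat v$ by $v_0$. By (C4), the mean part changes by $O(\lambda_n\rho^2)$. By Lemma 2 with $\eta=\lambda_n\rho$ and $b=C\rho$, the centered part changes by $o_p(\rho^2)$. ∎

### S.2 The limiting Gaussian field

High-dimensional fields with isotropic increments have been studied as models of a particle in a random potential (Mézard and Parisi, 1991; Fyodorov and Sommers, 2007; Klimovsky, 2012). We need the following explicit case.

**Lemma 4.** *As $p\to\infty$, $p^{-1/2}E\sup_{\|t\|=1}B(t)\to\Gamma=(27/2)^{1/4}$.*

**Proof.** On the unit sphere, $B$ has the same increments as the field with covariance $\xi(s^Tt)$, where
$$
\xi(q)=2^{-1/2}\big(1-\sqrt{1-q}\big).
$$
This power series has nonnegative coefficients. Fix $b\in(2/3,1)$ and put $\zeta(q)=\xi(bq)$. The field is a sum $H+H'$ of independent fields with covariances $\zeta$ and $\xi-\zeta$.

The increments of $H'$ have variance at most $\min\{\|s-t\|,4\sqrt{1-b}\}$. By Dudley's bound, $p^{-1/2}E\sup H'\to0$ as $b\to1$, uniformly in $p$. Since
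$$
E\sup H\le E\sup(H+H')\le E\sup H+E\sup H',
$$
it suffices to evaluate (T4) for $\zeta$ and let $b\to1$. This is a case of full replica symmetry breaking (compare Chen and Sen, 2017), and we verify the minimum directly.

We have $\xi'(q)=2^{-3/2}(1-q)^{-1/2}$ and $\xi''(q)=2^{-5/2}(1-q)^{-3/2}$. Let $q_0=2/(3b)$ and $\varkappa=\zeta''(q_0)$. Then $\zeta'(q_0)=q_0\varkappa$.

On $[0,q_0]$ use $1/\phi\ge2\sqrt\varkappa-\varkappa\phi$, together with $\zeta''\le\varkappa$ and $\phi\le\phi(0)$. This gives
$$
\zeta'(0)\phi(0)+\int_0^{q_0}\Big(\zeta''\phi+\frac1\phi\Big)\ge2q_0\sqrt\varkappa+\phi(0)\{\zeta'(q_0)-q_0\varkappa\}=2q_0\sqrt\varkappa .
$$
On $[q_0,1]$ use $\zeta''\phi+1/\phi\ge2\sqrt{\zeta''}$.

Equality holds throughout for $\phi=\min\{\varkappa^{-1/2},(\zeta'')^{-1/2}\}$. This function is admissible, because $(\zeta'')^{-1/2}$ is a multiple of $(1-bq)^{3/4}$. The limit in (T4) is therefore
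$$
\tfrac23\sqrt{\xi''(2/3)}+\int_{2/3}^b\sqrt{\xi''(q)}\,dq .
$$
As $b\to1$ this tends to $6^{-1/4}+2\cdot6^{-1/4}=\Gamma$. ∎

Fix $R\ge2$, and define on $\mathbb B_R$
$$
W(t)=\frac{2B(t)}{\Gamma\sqrt p}-\frac{\|t\|^2}2 .
$$
For $\kappa\in(0,1)$ write $\ell=\log(3R/\kappa)$. Dudley's bound gives
$$
E\sup_{s,t\in\mathbb B_R,\ \|s-t\|\le\kappa}|W(s)-W(t)|\le C\sqrt{\kappa\ell}. \tag{7}
$$
Given a sequence of $1$-Lipschitz functions $\varphi_n$, put
$$
A_\delta=\{t\in\mathbb B_R:|\varphi_n(t)-E\varphi_n(g/\sqrt p)|\ge\delta\}.
$$

**Lemma 5.** *We have $E\sup_{\mathbb B_R}W\to3/2$. For each $\delta>0$, $\limsup E\sup_{A_\delta}W<3/2$.*

**Proof.** By Lemma 4 and scaling, the expected supremum of $W$ over the sphere of radius $r$ tends to $2\sqrt r-r^2/2$. This function has the unique maximum $3/2$, at $r=1$. Discretize the radius and apply (7) and (T3). This proves the first claim.

For $\gamma>0$, let $S=\{t\in\mathbb B_R:W(t)\ge\sup W-\gamma\}$. The same discretization shows that, if $\gamma$ is small, then with probability tending to one
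$$
S\subset\{t:|\,\|t\|-1|\le\delta/4\}. \tag{8}
$$

We next bound the size of $S$ by perturbing the field, in the spirit of Chatterjee (2014). Take $g$ independent of $B$, and let $\omega(S)=E_g\sup_{t\in S}g^Tt\ge0$.

Since $\|s-t\|^2\le2R\|s-t\|$, the increments of $W(t)+\lambda g^Tt/\sqrt p$ have variances no larger than those obtained by multiplying $B$ by $1+C\lambda^2$ in $W$. By (T2) and Dudley's bound,
$$
E\sup W-\gamma+\frac{\lambda E\omega(S)}{\sqrt p}\le E\sup_t\Big\{W(t)+\frac{\lambda g^Tt}{\sqrt p}\Big\}\le E\sup W+C\lambda^2 .
$$
Taking $\lambda=\sqrt\gamma$ gives $E\omega(S)\le C\sqrt{\gamma p}$. By Markov's inequality and Sudakov's minoration, with probability at least $1/2$ the set $S$ contains a $\delta/4$-net of itself with at most $\exp(C\gamma p/\delta^2)$ points.

Let $O$ be an independent uniform random rotation. Then $OS$ has the same law as $S$. For fixed $t\ne0$ and large $p$, concentration on the sphere gives
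$$
\Pr\big\{|\varphi_n(Ot/\|t\|)-E\varphi_n(g/\sqrt p)|\ge\delta/2\big\}\le2e^{-c\delta^2p}.
$$
Choose $\gamma$ so small that $C\gamma/\delta^2<c\delta^2/2$. A union bound over the net, together with (8), shows that
$$
\Pr(S\cap A_\delta=\emptyset)\ge1/2-o(1).
$$
If $E\sup_{A_\delta}W>3/2-\gamma/2$ along a subsequence, then (T3) forces this probability to tend to zero along it. This contradiction proves the second claim. ∎

### S.3 Comparison of the empirical and Gaussian fields

Let $G_n$ be the Gaussian field with the same mean and covariance as $L_n$. Define the seminorm
$$
d(u)=E\{w(X)|X^Tu|\}/\sigma^2,
$$
which satisfies $d(u)\le C\|u\|$. Definition (3) is equivalent to $r_n^3=\Gamma^2\sigma^2p/(4\bar h^2n)$. Hence (C3) and (C4) give, uniformly on $\mathbb B_R$,
$$
EG_n(t)=-\frac{t^TQt}{2\bar h}+O(\rho),\qquad 
\operatorname{var}\{G_n(s)-G_n(t)\}=\frac4{\Gamma^2p}\{d(s-t)+O(\rho)\}. \tag{9}
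$$

The next lemma is a Lindeberg replacement in a soft maximum, as in Carmona and Hu (2006) and Chatterjee (2006).

**Lemma 6.** *Fix $\ell$. Uniformly over deterministic sets $T\subset\mathbb B_R$ with $\log|T|\le\ell p$,*
$$
E\big|\max_TL_n-E\max_TG_n\big|\to0 .
$$

**Proof.** Write $p(L_n-EL_n)=\sum_i\xi_i$, where the fields $\xi_i$ are independent and centered. By (C2) and (C3),
$$
|\xi_i(t)|\le C\rho,\qquad E\xi_i(t)^2\le C\rho^3 .
$$
Let $\lambda=\rho^{-1/3}$ and $F(x)=\lambda^{-1}\log\sum_{t\in T}e^{\lambda x_t}$. Then $0\le F(x)-\max_tx_t\le\ell p\rho^{1/3}$.

Replace the $\xi_i$, one at a time, by independent Gaussian fields with the same covariance. At a given step, let $x$ be the sum of $pEL_n$ and all the other terms. Let $\langle\cdot\rangle$ denote the average over $T$ with weights proportional to $e^{\lambda x_t}$. For either version $\xi$ of the current term,
$$
F(x+\xi)-F(x)=\lambda^{-1}\log\langle e^{\lambda\xi}\rangle=\langle\xi\rangle+\frac\lambda2\big(\langle\xi^2\rangle-\langle\xi\rangle^2\big)+\mathcal R .
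$$
The first two terms have the same expectation for both versions.

The third derivative of $s\mapsto\log\langle e^{s\xi}\rangle$ is a third cumulant. By Jensen's inequality, its absolute value is at most $8\langle|\xi|^3e^{s(\xi-\langle\xi\rangle)}\rangle$. For $0\le s\le\lambda$, this has expectation at most $C\rho^4$ in the bounded case. In the Gaussian case, the Cauchy–Schwarz inequality gives $C\rho^{9/2}$.

Thus $E|\mathcal R|\le C\lambda^2\rho^4$, and the $n$ replacements cost at most $Cn\lambda^2\rho^4=Cp\rho^{1/3}$. Dividing by $p$ gives $E\max_TL_n-E\max_TG_n\to0$.

Finally, the Efron–Stein inequality yields
$$
\operatorname{var}\big(p\max_TL_n\big)\le E\max_{t\in T}\sum_i\xi_i(t)^2+Cn\rho^3 .
$$
The summands lie in $[0,C\rho^2]$ and have means at most $C\rho^3$. An exponential moment bound shows that the expected maximum is at most $C\rho^2(\ell p+n\rho)=O(p)$. So $\operatorname{var}(\max_TL_n)=O(1/p)$. ∎

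The seminorm $d$ need not be close to the Euclidean norm, and $Q$ need not be close to $\bar hI_p$. We now show that the discrepancies are confined to components of negligible entropy. Splitting off large coordinates is familiar from the study of threshold functions (Servedio, 2007).

**Lemma 7.** *For each $\alpha\in(0,1)$ there is a constant $C_\alpha$ with the following property. The ball $\mathbb B_R$ can be partitioned into at most $p^{C_\alpha}$ cells, and each $t\in\mathbb B_R$ can be written as an orthogonal sum $t^\sharp+t^\flat$, so that for $s,t$ in the same cell*
$$
\|s^\sharp-t^\sharp\|\le\alpha,\qquad \big|d(s^\flat-t^\flat)-\|s^\flat-t^\flat\|\big|\le C\alpha,\qquad \|Dt^\flat\|\le C\alpha .
$$

**Proof.** Call $u$ *admissible* if $u_1=0$, $\|u\|\le2R$ and $\|u\|_\infty\le\eta$. Put $\chi_u=|X^Tu|-E|X^Tu|$.

Consider orthogonal admissible vectors $u,u'$ as $\eta\to0$. By Lyapunov's theorem, every weak limit of $(X^Tu,X^Tu')$ has independent centered normal components. The fourth moments are bounded. We can therefore choose $\eta$, depending only on $\alpha$, $R$ and $K$, such that for all such vectors
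$$
\big|E|X^Tu|-\sqrt{2/\pi}\,\|u\|\big|\le\alpha,\qquad |E\chi_u\chi_{u'}|\le\frac{\alpha^2}{2K^2}.
$$

Call an admissible $u$ *bad* if $|E\{w(X)\chi_u\}|>\alpha$. If $u^1,\dots,u^m$ are pairwise orthogonal and bad, then for suitable signs
$$
m^2\alpha^2\le K^2E\Big(\sum_j\pm\chi_{u^j}\Big)^2\le4K^2R^2m+m^2\alpha^2/2 .
$$
Hence $m\le C/\alpha^2$.

Let $V$ be spanned by a maximal such family, the first basis vector $e_1$, and the eigenvectors of $D$ whose eigenvalues exceed $\alpha$ in absolute value. By (5), $\dim V\le C/\alpha^2$. Every $u\perp V$ satisfies $\|Du\|\le\alpha\|u\|$. If $u\perp V$ is admissible, then it is not bad, so $|d(u)-\|u\||\le C\alpha$.

For $J\subset\{1,\dots,p\}$, let $\Pi_J$ be the orthogonal projection on $V+\operatorname{span}\{e_j:j\in J\}$. Given $t$, start from $J=\emptyset$. As long as some coordinate $j$ of $t-\Pi_Jt$ exceeds $\eta/2$ in absolute value, add $j$ to $J$. Each addition lowers $\|t-\Pi_Jt\|^2$ by at least $\eta^2/4$, so the procedure ends with $|J|\le4R^2/\eta^2$.

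Set $t^\sharp=\Pi_Jt$ and $t^\flat=t-t^\sharp$. Group the points first by $J$, and then by a partition of the values of $t^\sharp$ into sets of diameter at most $\alpha$. The dimensions involved are bounded, so there are at most $p^{C_\alpha}$ cells. Within a cell, $s^\flat-t^\flat$ is admissible and orthogonal to $V$. ∎

**Lemma 8.** *We have $\sup_{\mathbb B_R}L_n\to3/2$ in probability. For each $\delta>0$ there is $\gamma>0$ such that $\Pr(\sup_{A_{2\delta}}L_n>3/2-\gamma)\to0$.*

**Proof.** *Upper bounds.* Let $A$ be $\mathbb B_R$ or $A_{2\delta}$, which we may assume nonempty. Let $T\subset A$ be a $\kappa$-net of $A$ with $\log|T|\le\ell p$. Lemma 2 and (9) show that (7) holds for $L_n$, up to an additional term $o(1)$. With Lemma 6, this gives
$$
E\big|\sup_AL_n-E\max_TG_n\big|\le C\sqrt{\kappa\ell}+o(1). \tag{10}
$$

Take the cells of Lemma 7. By (T3),
$$
E\max_TG_n\le\max_{\mathcal C}E\max_{T\cap\mathcal C}G_n+o(1),
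$$
where $\mathcal C$ ranges over the cells that meet $T$.

For $s,t\in\mathcal C$, (9) and Lemma 7 show that the variances of $G_n(s)-G_n(t)$ and $W(s^\flat)-W(t^\flat)$ differ by at most $C(\alpha+\rho)/p$. Also,
$$
t^TQt=(t^\sharp)^TQt^\sharp+\bar h\|t^\flat\|^2+O(\alpha),
$$
so that $EG_n(t)\le EW(t^\flat)-c\|t^\sharp\|^2+C\alpha+o(1)$. By (T2),
$$
E\max_{T\cap\mathcal C}G_n\le E\max_{t\in T\cap\mathcal C}W(t^\flat)-c\min_{t\in T\cap\mathcal C}\|t^\sharp\|^2+C\sqrt{\alpha\ell}+o(1). \tag{11}
$$
By Lemma 5, the first two terms on the right total at most $3/2+o(1)$.

Now let $A=A_{2\delta}$ and $\alpha\le\delta/2$. There are two kinds of cell.

- If $\|t^\sharp\|\le\delta$ throughout $T\cap\mathcal C$, then every $t^\flat$ lies in $A_\delta$, and the second claim of Lemma 5 applies.
- Otherwise $\|t^\sharp\|\ge\delta/2$ throughout $T\cap\mathcal C$, and the second term in (11) is at most $-c\delta^2/4$.

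In both cases the first two terms total at most $3/2-2\gamma+o(1)$, for some $\gamma>0$ that does not depend on $\alpha$ or $\kappa$. Insert these bounds in (10), and let $n\to\infty$, then $\alpha\to0$, then $\kappa\to0$. This proves both upper bounds.

*Lower bound.* Let $T$ be a $\kappa$-net of $\mathbb B_R$ with $\log|T|\le\ell p$. By (7), Lemma 5 and (T3), some cell $\mathcal C$ satisfies
$$
E\max_{T\cap\mathcal C}W\ge3/2-C\sqrt{\kappa\ell}-o(1).
$$
Let $T'=\{t^\flat:t\in T\cap\mathcal C\}$. Passing from $t$ to $t^\flat$ does not decrease the mean of $W$, and changes the variances of its increments by at most $C\alpha/p$.

On $T'$, the means of $W$ and $G_n$ differ by at most $C\alpha+o(1)$, and the variances of their increments by at most $C(\alpha+\rho)/p$. Two applications of (T2) give
$$
E\max_{T'}G_n\ge3/2-C\sqrt{\kappa\ell}-C\sqrt{\alpha\ell}-o(1).
$$
Apply Lemma 6 to $T'$, and take limits in the same order as before. ∎

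### S.4 Proofs of the main results

**Proof of Theorem 1.** Let $\hat t=\hat\theta/r_n$. By Lemma 3, $\limsup\Pr(\hat t\notin\mathbb B_R)$ can be made arbitrarily small by taking $R$ large. On the event $\hat t\in\mathbb B_R$, (2) and Lemmas 3 and 8 give
$$
L_n(\hat t)=\sup_{\mathbb B_R}L_n+o_p(1)=3/2+o_p(1). \tag{12}
$$
By Lemma 8, $\Pr(\hat t\in A_{2\delta})\to0$ for every $\delta>0$. This proves the general statement. The statement about the norm is the case $\varphi_n(t)=\|t\|$.

For LQS, Lemma 1 gives (2). We check (C2)–(C4), enlarging $K$ if necessary. The VC bound in the proof of Lemma 1 gives (C2). Since $f'(0\mid x)=0$, (C5) keeps $v_0$ away from zero.

For $s<t$ in $(-v_0/2,v_0/2)$,
$$
E\big[\{\psi(Z,s,v_0)-\psi(Z,t,v_0)\}^2\mid X\big]=\int_s^t\{f(u+v_0\mid X)+f(u-v_0\mid X)\}\,du .
$$
This gives the second inequality in (C3). Outside that range, that inequality follows from the first one, which holds because $f$ is bounded.

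Finally,
$$
\begin{aligned}
\partial_s\mu(x,s,v)&=f(s+v\mid x)-f(s-v\mid x),\\
\partial_v\mu(x,s,v)&=f(s+v\mid x)+f(s-v\mid x)-2f(v\mid x).
\end{aligned}
$$
The first derivative has the sign of $-s$ or vanishes, and the second is $O\{\min(|s|,1)\}$. Taylor's theorem and $h\ge2/K$ now give (C4). ∎

**Proof of Theorem 2.** Apply Theorem 1 to a constant multiple of $t\mapsto\|Dt\|$. By (5), its Gaussian mean is $O(p^{-1/2})$, so $\|D\hat t\|=o_p(1)$. Hence $\hat t^TQ\hat t=\bar h+o_p(1)$, and the first limit follows from the expansion of $M$. The second limit follows from (2), Lemma 3 and (12).

For LQS, Lemma 1 and the second limit give
$$
\tau=\mathbb P_nm_{0,\hat v}+\tfrac32\bar hr_n^2+o_p(\rho^2).
$$
The variables $F_0(|\varepsilon_i|)$ are uniform. By equicontinuity of the uniform empirical process,
$$
\mathbb P_nm_{0,\hat v}=F_0(\hat v)+\mathbb Dm_{0,v_0}+o_p(n^{-1/2}).
$$
Also $F_0(\hat v)=\tau+\bar w(\hat v-v_0)+O_p(p/n)$. These three displays and expansions combine to give (4). The last assertion holds because $\sqrt n\,r_n^2\asymp(p^4/n)^{1/6}$. ∎

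**Proof of Corollary 1.** Theorem 1 holds for every deterministic sequence $\varphi_n$, so the convergence is uniform over $1$-Lipschitz functions. Condition on the second half of the sample, and take $\varphi_n(t)=t^T\hat\theta^{(2)}/\|\hat\theta^{(2)}\|$. This shows that the two half-sample errors are asymptotically orthogonal. Each has norm $\{1+o_p(1)\}2^{1/3}r_n$, which proves (a).

For a bounded Lipschitz function $\phi$, the map
$$
t\mapsto|J_n|^{-1}\sum_{j\in J_n}\phi(\sqrt p\,t_j)
$$
has a bounded Lipschitz constant. By Theorem 1, its value at $\hat t$ tends in probability to $E\phi(g_1)$. Taking $J_n=\{1,\dots,p\}$ and using (a) proves (b). Taking expectations, and using permutation invariance and (a), proves (c). ∎

**Proof of Theorem 3.** Take $\psi(Z,s,v)=Y\,I(U+s>0)$, which does not involve $v$, and set $\hat v=v_0$. Then (2) holds. Condition (C2) follows from the VC dimension of halfspaces. We have
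$$
E\big[\{\psi(Z,s,v)-\psi(Z,t,v)\}^2\mid X\big]=\Big|\int_{-t}^{-s}f(u\mid X)\,du\Big|,\qquad 
\mu(X,s,v)=\int_{-s}^0a(u,X)\,du .
$$
The sign condition in (C6) gives $a(0,x)=0$ and the required monotonicity of $\mu$. Taylor's theorem gives the rest of (C3) and (C4).

The misclassification probability of the rule indexed by $\beta_0+\theta$ equals $P(Y=1)-Pm_{\theta,v_0}$, and the same identity holds under $\mathbb P_n$. The claims now follow from Theorems 1 and 2 and Corollary 1. ∎
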